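\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,latexsym,amsthm}
\newcommand{\F}{\mathbf F_q}
\newcommand{\FF}{\mathbf F}
\newcommand{\K}{\overline{K}_c}
\newcommand{\p}{\mathfrak p}
\newcommand{\rr}{\mathfrak r}
\newcommand{\PP}{\mathfrak P}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\td}{trdeg}
\begin{document}
\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\pagestyle{plain}
\title{An Effective Nullstellensatz in $\F$-Linear Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an effective Nullstellensatz for polynomials in $z_i$ and
$e(z_i)$, where $e$ is the exponential of a Drinfeld module at a finite
or an infinite place: a system of degree at most $D$ which can be solved
to within $q^{-D^\kappa}$ has an exact solution nearby. Hence isolated
solutions have finite transcendence type, and solvability is decidable.
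The Nullstellensatz holds for general linear Frobenius difference
systems. We deduce a lower bound for the transcendence degree of
Volkenborn-type integrals, and the analogue of Schanuel's conjecture for
all Drinfeld modules at all finite places.
\end{abstract}

\section{INTRODUCTION}

Let $k=\F (x)$, $K=\F ((x))$, $O=\F [[x]]$, and let $\K$ be the
completed algebraic closure of $K$, with $|x|=q^{-1}$. Kochubei
\cite{Ko} constructed a calculus for $\F$-linear functions on $O$, which
includes an integral of the Volkenborn type. His formula
$$
\int \limits _OC_y(z)\,dy=\log _C(z)-z
$$
connects the Carlitz module with the Carlitz logarithm, and thereby with
the Carlitz exponential $e_C$.

Two questions arise about the numbers produced by such a calculus. Which
algebraic relations do they satisfy? How nearly can they satisfy a
relation which does not hold? For the exponential, the expected answer to
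the first question is the analogue of Schanuel's conjecture proposed by
Denis (see \cite{BP,Pe}). The second question goes beyond that
conjecture; for its classical form see \cite{W}.

At the infinite place, Thiery \cite{T} proved a theorem of the
Lindemann-Weierstrass type, and the logarithms of algebraic points were
treated by Papanikolas \cite{Pa} and by Chang and Papanikolas \cite{CP},
on the basis of \cite{ABP}. For finite places see \cite{CWY,Ch,Ma}. In
all these works either the arguments or the values of the exponential are
algebraic, or the underlying motive is defined over $\bar k$. A proof of
the classical Schanuel conjecture was announced very recently (see
\cite[Remark 1]{La}); we have not seen it and do not use it.

In this paper we start from the second question, and impose no
algebraicity condition on the points. Let $e$ be the exponential of a
Drinfeld module defined over $\bar k$. Let $P_1,\ldots ,P_m$ be
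polynomials over $\F$, of degree at most $D$, in $x$, $z_1,\ldots ,z_n$,
$e(z_1),\ldots ,e(z_n)$. We show (Theorem 2) that if they have no common
zero in a polydisc, then
$$
\max _i|P_i(x,z,e(z))|\ge q^{-D^\kappa }
$$
on the concentric polydisc of $q$ times smaller radius. The exponent
$\kappa$ depends only on the module and on $n$, and the polydisc may vary
with $D$. It follows that every isolated solution of a system of
exponential equations generates a field of finite transcendence type, and
that solvability of such systems is decidable. We make no attempt to find
the best value of $\kappa$.

This result is a special case of a Nullstellensatz for linear Frobenius
difference systems (Theorem 1), which also answers the first question.
We bound from below the transcendence degree of the integrals of
solutions of linear equations in the Carlitz operator $\Delta$ (Theorem 3
and Corollary 3). Then we prove Schanuel's conjecture for every Drinfeld
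module at a finite place (Theorem 4). In the Carlitz case it states that
$$
\td _kk(z_1,\ldots ,z_n,e_C(z_1),\ldots ,e_C(z_n))\ge n
$$
for any $k$-linearly independent $z_i\in \K$ in the disc of convergence.

Several of our tools are known. Generating functions were introduced by
Anderson \cite{An}, and their rapid convergence is essential in
\cite{ABP}. Frobenius equations were treated as Mahler equations by Denis
\cite{De}. The passage from a very small polynomial to an invariant prime
ideal comes from the zero estimates of Nesterenko and Nishioka (see
\cite{N}). For Mahler functions in characteristic zero, values at
transcendental points were studied in \cite{Am,Z}, and a Liouville-type
inequality at algebraic points was proved in \cite{AF}. For ordinary
polynomials, inequalities like ours go back to Brownawell \cite{B}.

The proof has two parts. We first collect the approximate relations at a
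point into a prime ideal, and show by counting dimensions that they
follow locally from no more equations than there are unknowns (Sect. 4).
Then we show, by induction on the dimension, that approximate solutions
of such a system lie near exact ones (Sect. 5).

\section{PRELIMINARIES}
\subsection{{\it Fields and Generating Functions} {\rm \cite{An,BGR,Ko}}}

We will have to enlarge the field of constants. Let $\FF$ be any
algebraically closed field containing $\F$. Put $K_\FF =\FF ((x))$, and
let $\Omega =\Omega _\FF$ be the completed algebraic closure of $K_\FF$.
For $\FF =\overline{\mathbf F}_q$ we have $\Omega =\K$. Let $v$ be the
valuation with $v(x)=1$. We extend it to $\Omega (t)$, and to the
completion of this field, by the Gauss rule
$v(\sum g_it^i)=\min v(g_i)$. The valuation of a vector, a matrix or a
set is the minimum over its elements. We denote by $\sigma$ the
continuous automorphism which fixes $t$ and raises elements of $\Omega$
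to the power $q$.

The {\it local degree} of a tuple $\gamma$ is
$[K_\FF (\gamma ):K_\FF ]$. An element has {\it size} at most $D$ if it
is a root of a polynomial in $\FF [x,X]$ which is monic in $X$ and has
total degree at most $D$. Any $\gamma \in \Omega$ with $v(\gamma )\ge 0$
and local degree at most $D$ lies within $|x|^R$ of an element of size at
most $D(R+1)$. Indeed, it suffices to truncate the coefficients of its
minimal polynomial modulo $x^{DR}$.

Standard facts on Tate algebras (Weierstrass division, Noether
normalization, the Nullstellensatz) can be found in \cite{BGR}. Since
$\FF$ is infinite, a non-zero series becomes distinguished in the last
variable after a linear change of variables over $\FF$. Its Weierstrass
degree is then the total degree of its normalized reduction.

Let $\mathcal H$ be the ring of Laurent series over $\K$ converging for
$|x|\le |t|\le 1$, with the supremum norm $\| \cdot \|$. Since
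$\sigma f(t)=f(t^{1/q})^q$, we have $\| \sigma f\| \le \| f\| ^q$.

The generating function of a continuous $\F$-linear function
$u:\ O\to \K$ is $U=\sum _{m\ge 0}u(x^m)t^{-m-1}$. The generating
function of $\Delta u(y)=u(xy)-xu(y)$ is $(t-x)U-u(1)$. If $u$ is
differentiable, then $|u(x^m)|\le \mbox{const}\cdot |x|^m$, so that
$\sigma U\in \mathcal H$. The interpolation formula for the indefinite
sum \cite[Sect. 6]{Ko} shows that the Volkenborn-type integral equals
\begin{equation}\label{int}
\int \limits _Ou(y)\,dy=\sum _{m=0}^\infty x^{-m-1}u(x^m)^q=\sigma U(x).
\end{equation}

\subsection{{\it Degree Bounds} {\rm \cite{Du,H,Kl,Mu}}}

In this subsection $d\ge 2$, and $c$ denotes constants depending only on
the number of variables.

\begin{lem}
Let $I,J$ be ideals of a polynomial ring over $\FF$, generated in degree
at most $d$.

{\rm (i)} The reduced Gr\"obner basis of $I$ for any monomial order has
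degree at most $d^c$. The quotient $I:J$, the elimination ideals of $I$,
and the minimal primes of $I$ are generated in degree at most $d^c$.

{\rm (ii)} $I$ contains a product of at most $d^c$ of its minimal primes,
repetitions being allowed. This holds over an arbitrary field.
\end{lem}

{\it Proof}. The bound for Gr\"obner bases is the theorem of \cite{Du}.
It gives the bounds for elimination ideals and, by means of auxiliary
variables, for quotients and saturations. By the B\'ezout inequality
\cite{H}, the sum of the degrees of the components of $I$ is at most
$d^c$. For a component $V$, the hypersurfaces of degree at most $\deg V$
containing $V$ cut it out as a set, and as a scheme at its smooth points
\cite[proof of Theorem 1]{Mu}. Saturating their ideal by a suitable
Jacobian minor, we get the ideal of $V$. Finally, (ii) follows from the
B\'ezout inequality and from Koll\'ar's theorem \cite{Kl} that
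$(\sqrt I)^m\subset I$ for some $m\le d^c$. Both statements descend from
the algebraic closure of a field. $\quad \Box$

\begin{lem}
Let $X,Z$ be two sets of variables. Let $\rr \subset \FF [X,Z]$ be a
prime ideal of dimension $b$ generated in degree at most $d$, and let
$\rr \cap \FF [X]$ have dimension $a$. For any integers $w,N\ge 1$, the
polynomials of degree at most $wN$ in $X$ and at most $N$ in $Z$ span
modulo $\rr$ a space of dimension at most $d^cw^aN^b$.
\end{lem}

{\it Proof}. Give the variables $X$ weight 1 and the variables $Z$ weight
$w$, and take a monomial order refining the weight. Our space lies in the
span of the standard monomials of weight at most $2wN$. The initial ideal
of $\rr$ is generated in degree at most $d_1\le d^c$. For a standard
monomial, let $S$ be the set of variables occurring in it with exponent
at least $d_1$. Then all monomials in $S$ are standard, so that $S$ is
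algebraically independent modulo $\rr$. Thus $S$ has at most $b$
elements, of which at most $a$ belong to $X$. Counting the monomials for
each $S$, we get the bound. $\quad \Box$

\begin{lem}
Let $v$ be a valuation on a polynomial ring over $\FF$, with values in
$[0,\infty ]$; the value $\infty$ is allowed on non-zero elements. Let
$L,D\ge 2$ be integers. There exist integers $d\ge D$ and $T$, with
$d^L\le T\le D^{c(L)}$, and a prime ideal $\PP$ generated in degree at
most $d$, such that $v(\PP )\ge T^L$ and
\begin{equation}\label{gap}
\deg P\le d^L,\ \ v(P)>T\quad \Longrightarrow \quad P\in \PP .
\end{equation}
\end{lem}

{\it Proof}. Let $n$ be the number of variables. Put $d_0=D$,
$d_{i+1}=d_i^{cL}$, with an integer $c$ from Lemma 1. Put $T_n=d_{n+1}$
and $T_i=T_{i+1}^{L+1}$. Start from $\PP _0=0$. Suppose that $\PP _i$ is
a prime generated in degree at most $d_i$, with $v(\PP _i)\ge T_i^L$, and
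that (\ref{gap}) fails for $\PP _i,d_i,T_i$ and some $P$. Then
$v(\PP _i+(P))\ge T_i$. By Lemma 1, some minimal prime $\PP _{i+1}$ of
$\PP _i+(P)$ has $v(\PP _{i+1})\ge T_i/d_{i+1}\ge T_{i+1}^L$, and it is
generated in degree at most $d_{i+1}$. The chain of primes is strictly
increasing, so the process stops at some $i\le n$. $\quad \Box$

\section{FROBENIUS SYSTEMS}

Let $\xi =(\xi _1,\ldots ,\xi _s)$ be parameters, $s\ge 1$. Consider the
system
\begin{equation}\label{sys}
Qf=A_0+A\,\sigma f,\qquad f=(f_1,\ldots ,f_r),
\end{equation}
where the scalar $Q$, the vector $A_0$ and the matrix $A$ have entries in
$\F [t,x,\xi ]$. We call it {\it normalized} if there is a non-zero
$Q_0\in \F [t]$ such that
$$
Q\equiv Q_0,\quad A_0\equiv 0,\quad A\equiv 0\pmod{x^{\nu +1}},\qquad
\nu =v(Q_0(x)).
$$
Fix a normalized system. A {\it point} is a vector $\gamma \in \Omega ^s$
with $v(\gamma )\ge 0$. For $\xi =\gamma$ the system has the solution
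\begin{equation}\label{ser}
f_\gamma =\sum _{i=0}^\infty \frac AQ\,\sigma \Bigl( \frac AQ\Bigr)
\cdots \sigma ^{i-1}\Bigl( \frac AQ\Bigr) \,
\sigma ^i\Bigl( \frac{A_0}Q\Bigr) .
\end{equation}
The $i$-th term has valuation at least $q^i$. If we apply $\sigma ^j$ to
it and put $t=x$, we get an element of valuation at least $q^{i+j}$. This
defines the values $\sigma ^jf_\gamma (x)$. Iterating (\ref{sys}) we see
that any solution $f\in \mathcal H^r$ with $\| f\| \le 1$ coincides with
$f_\gamma$, and that $f(x)=f_\gamma (x)$.

Let $Y,Z$ be two sets of $r$ variables. For $P\in \FF [t,x,\xi ,Y,Z]$
write
$$
P\ev \gamma =P(t,x,\gamma ,f_\gamma ,f_\gamma (x)).
$$
We say that $\gamma$ is a {\it zero} of $P$ if $P\ev \gamma =0$. By
(\ref{ser}), $P\ev \xi$ is a series in $\FF [t,Q_0^{-1}][\xi ][[x]]$. It
lies in $\FF [\xi ][[x]]$ if $P\in \FF [x,\xi ,Z]$. Therefore
\begin{equation}\label{lip}
v(P\ev \gamma )\ge 0,\qquad
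v(P\ev \alpha -P\ev \gamma )\ge v(\alpha -\gamma ).
\end{equation}

Fix a number $\mu$. We call $\gamma$ {\it regular} if
$$
v\bigl( \det A(x^{q^{-j}},x,\gamma )\bigr) \le \mu \quad
\mbox{for all }j\ge 0.
$$
We assume that regular points exist, so that $\det A\ne 0$. From now on
$c$ denotes constants depending only on the system and on $\mu$. In
particular, they do not depend on $\FF$.

Solving (\ref{sys}) for $\sigma f$ and iterating, we get
$\sigma ^jf=\Theta _j^{-1}\Lambda _j(f)$. Here
$\Theta _j=\prod _{i<j}\sigma ^i\det A$, and $\Lambda _j$ is an affine
map whose coefficients are polynomials in $t,x,\xi$ of degree at most
$cq^j$. At a regular point $v(\det A)\le \mu$ and
$v(\Theta _j(x))\le \mu q^j$. Let $\sigma$ act on $\FF [t,x,\xi ,Y]$ by
fixing $t,Y$ and raising elements of $\FF [x,\xi ]$ to the power $q$. For
$P$ in this ring, of degree at most $N$, put
$$
P^*=P(x,x,\xi ,Z),\qquad
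P^{[j]}=\Theta _j^N\cdot (\sigma ^jP)\bigl( t,x,\xi ,
\Theta _j^{-1}\Lambda _j(Y)\bigr) .
$$
Then $P^{[j]}$ is a polynomial of degree at most $cNq^j$ in $t,x,\xi$ and
at most $N$ in $Y$, and
\begin{equation}\label{tw}
P^{[j]}\ev \gamma =\Theta _j^N\,\sigma ^j(P\ev \gamma ),\qquad
v(P^{[j]}\ev \gamma )\ge q^jv(P\ev \gamma ).
\end{equation}

The next lemma compares a function with its values.

\begin{lem}
Let $P\in \FF [t,x,\xi ,Y]$, $\deg P\le N$, and $l\ge 1$.

{\rm (i)} If $v(P\ev \gamma )\ge q^l$, then
$v(P^*\ev \gamma )\ge q^l-\nu Nl$. In particular, a zero of $P$ is a zero
of $P^*$.

{\rm (ii)} Let $\gamma$ be regular, of local degree at most $D$, and let
$v(P\ev \gamma )\le T$. If $q^l\ge DT+1$ and $q^j>cDNl$, then
$$
v(P^{[j]*}\ev \gamma )<q^j(DT+1+\mu N).
$$
\end{lem}

{\it Proof}. Put $E=P\ev \gamma$ and $Q_l=\prod _{i<l}\sigma ^iQ$.
Replace $f_\gamma$ by the sum of the first $l$ terms of (\ref{ser}). We
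obtain $G\in K_\FF (\gamma )[t]$, with $v(G)\ge 0$ and $\deg G\le cNl$,
such that for all $j\ge 0$
\begin{equation}\label{tr}
v\Bigl( E-\frac G{Q_l^N}\Bigr) \ge q^l,\qquad
v\Bigl( \sigma ^jE(x)-\frac{\sigma ^jG(x)}{\sigma ^jQ_l(x)^N}\Bigr)
\ge q^{j+l}.
\end{equation}
Here $v(Q_l)=0$ and $v(\sigma ^jQ_l(x))=\nu l$. Taking $j=0$ we get (i).

In case (ii) we have $v(G)\le T$. Let $G_1=\sum g_it^i\in K_\FF [t]$ be
the norm of $G$ from $K_\FF (\gamma )$. Then $v(G_1)\le DT$,
$\deg G_1<q^j$, and $G_1/G$ is a polynomial with $v(G_1/G)\ge 0$. The
non-zero terms of the sum $\sigma ^jG_1(x)=\sum g_i^{q^j}x^i$ have
valuations $q^jv(g_i)+i$, which are distinct modulo $q^j$. Hence
$$
v(\sigma ^jG(x))\le v(\sigma ^jG_1(x))<q^j(DT+1)\le q^{j+l}.
$$
By (\ref{tr}), $v(\sigma ^jE(x))<q^j(DT+1)$. It remains to multiply by
$\Theta _j(x)^N$. $\quad \Box$

\section{APPROXIMATE RELATIONS}

Let $L$ be a sufficiently large constant, and let $D$ be sufficiently
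large in terms of $L$. The constants $c$ will not depend on $L$, so we
may assume that $L$ exceeds all of them.

Let $\gamma$ be a regular point of local degree at most $D$. Apply Lemma
3 to the valuation $P\mapsto v(P\ev \gamma )$ on $\FF [t,x,\xi ,Y,Z]$. We
get $d,T,\PP$, and the prime ideals
$$
\p _0=\PP \cap \FF [x,\xi ],\quad \p =\PP \cap \FF [t,x,\xi ,Y],\quad
\rr =\PP \cap \FF [x,\xi ,Z].
$$
By Lemma 1, they are generated in degree at most $d^c$.

The same bound holds for $\p \cap \FF [t,x,\xi ]$. By the Gauss rule and
(\ref{gap}), the coefficients of its generators with respect to $t$ lie
in $\p _0$. Thus $\p \cap \FF [t,x,\xi ]=\p _0[t]$. Write
$$
\dim \p _0=a,\quad \dim \p =a+1+g,\quad \dim \rr =b.
$$

Let $\p ^*=\{ P^*:\ P\in \p \}$. Applying Lemma 4(i) and (\ref{gap}) to
the generators of $\p$, and noting that $t-x\notin \p$, we find that
\begin{equation}\label{star}
\p ^*\subset \rr ,\qquad \dim \p ^*\le a+g.
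\end{equation}

\begin{lem}
The inequality $b\ge g+1$ holds.
\end{lem}

{\it Proof}. Let $N=d^{c_1}$, where $c_1$ is a large integer independent
of $L$. Let $j$ be the least integer with $q^j\ge Nd^2$, and $l$ the
least integer with $q^l\ge DT+1$. Since $l$ is bounded by $\log D$ times
a function of $L$, we have $q^j>cDNl$.

Among $t,x,\xi ,Y$ choose $a+1+g$ variables algebraically independent
modulo $\p$. Let $W$ be the space of polynomials of degree at most $N$ in
these variables. If $0\ne P\in W$, then $v(P\ev \gamma )\le T$ by
(\ref{gap}). Lemma 4(ii) gives $v(P^{[j]*}\ev \gamma )<T^L$, so that
$P^{[j]*}\notin \rr$.

Thus the map $P\mapsto P^{[j]*}\bmod \rr$ is injective on $W$. It is
semilinear with respect to an automorphism of $\FF$, so it preserves
dimensions. By Lemma 2 with $w=cq^j\le cqNd^2$,
$$
N^{a+1+g}\le d^cN^{a+b},
$$
where $c$ does not depend on $c_1$. Taking $c_1>c$ we obtain the result.
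$\quad \Box$

\begin{lem}
If $v(\alpha -\gamma )\ge 2T$ and $\alpha$ is a zero of $\p _0$, then
$\alpha$ is a zero of $\p$.
\end{lem}

{\it Proof}. Let $P_i$ be generators of $\p$ of degree at most $d^c$, and
let $\Sigma$ be the field of fractions of $\FF [t,x,\xi ]/\p _0[t]$. By
Lemma 1(ii), there is $m\le d^c$ such that any ideal of $\Sigma [Y]$
generated in degree at most $\max \deg P_i$ contains the $m$-th power of
its radical. Choose $j$ with $m<q^j\le qm$. By (\ref{tw}) and
(\ref{gap}), we have $P_i^{[j]}\in \p$.

The prime ideal $\p \Sigma [Y]$ has dimension $g$. Let $J\subset \Sigma
[Y]$ be generated by the $P_i^{[j]}$. It is obtained from $\p \Sigma [Y]$
by the extension of scalars $\sigma ^j:\ \Sigma \to \Sigma$, followed by
an affine change of variables. This change is invertible, since $Q$ and
$\det A$ are non-zero in $\Sigma$. Hence $J$ also has dimension $g$, and
$\p \Sigma [Y]$ is a minimal prime of $J$.

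It follows that $\p ^m\subset (\p _0,P_i^{[j]})$ after localization at
$\p$. By Lemma 1(i), applied to the quotient of these ideals, there is
$\theta \notin \p$ of degree at most $d^c$ with
$$
\theta \,\p ^m\subset (\p _0,P_1^{[j]},P_2^{[j]},\ldots ).
$$
Put $\eta =v(\p \ev \alpha )$. By (\ref{gap}) and (\ref{lip}), we have
$v(\theta \ev \alpha )\le T$ and $\eta \ge 2T$. Evaluating the inclusion
at $\alpha$ and using (\ref{tw}), we get
$$
T+m\eta \ge q^j\eta \ge (m+1)\eta .
$$
This is possible only if $\eta =\infty$. $\quad \Box$

\section{THE NULLSTELLENSATZ}

A {\it $D$-disc of dimension $n$} is a set of points
$$
B=\{ \beta +x^R(w_1\varepsilon _1+\cdots +w_n\varepsilon _n):\
w_i\in \Omega ,\ |w_i|\le 1\} .
$$
Here $\varepsilon _i\in \FF ^s$ are linearly independent, $R$ is an
integer with $0\le R\le D$, and the coordinates of $\beta$ have size at
most $D$. We also require all points of $B$ to be regular, over any
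extension of $\FF$. Denote by $B^-$ the subset where all $|w_i|\le |x|$.

Suppose that $\gamma \in B$ has local degree at most $D'$, where
$D'\ge D$, and let $R\le R'\le D'$. By Sect. 2.1, the set
$B_1=\{ \xi \in B:\ v(\xi -\gamma )\ge R'\}$ is a $D'^c$-disc, whose
center can be chosen so that $\gamma \in B_1^-$.

\begin{teo}
There is a constant $\kappa$, depending only on the system and on $\mu$,
with the following property. Let $B$ be a $D$-disc, $D\ge 2$, and let
$\rho =(\rho _1,\ldots ,\rho _m)$ be polynomials in $\FF [x,\xi ,Z]$ of
degree at most $D$. If $v(\rho \ev \alpha )\ge D^\kappa$ for some
$\alpha \in B^-$, then $\rho$ has a zero in $B$.
\end{teo}

We use induction on the dimension of $B$, for all fields $\FF$
simultaneously. The following lemma settles the systems which are not
overdetermined. For the other systems it provides a point to which
Sect. 4 applies.

\begin{lem}
Assume Theorem 1 for discs of dimension less than $n$. There is $c$ with
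the following property. Suppose that $B$ has dimension $n$, that $\rho$
has no zero in $B$, and that $H=v(\rho \ev \alpha )\ge D^c$ for some
$\alpha \in B^-$. Then $m>n$, and $B$ contains a point $\gamma$ of local
degree at most $D^c$ with $v(\rho \ev \gamma )\ge H/D^c$.
\end{lem}

{\it Proof}. Put $\pi =x^{1/s}$ and $K_1=K_\FF (\beta ,\pi )$. We regard
the $\rho _j$ as elements of norm at most 1 of the Tate algebra
$K_1\langle w_1,\ldots ,w_n\rangle$. They generate the unit ideal, so
they have no common zero in $B$ over any extension of $\FF$.

We make $n$ steps. At each step we multiply the radii of the first few
coordinates by $|\pi |$, normalize these radii to 1, and change these
coordinates linearly over $\FF$. All the resulting polydiscs contain
$B^-$. After $i$ steps we will have $\FF$-linear combinations
$\rho _1',\ldots ,\rho _i'$ of the $\rho _j$ with the following
properties, stated in the current coordinates $w$.

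(a) The algebra
$\mathcal A_i=K_1\langle w\rangle /(\rho _1',\ldots ,\rho _i')$ is
locally free of rank $\delta \le D^c$ over $K_1\langle u\rangle$, where
$u=(w_1,\ldots ,w_{n-i})$.

(b) The corresponding analytic space $X_i$ has an $\Omega$-point
$\alpha _i$ with $v(w(\alpha _i)-w(\alpha ))\ge H/D^c$.

Note that (b) implies $\alpha _i\in B^-$ and
$H_i=v(\rho \ev{\alpha _i})\ge H/D^c$. For $i=0$ take $\alpha _0=\alpha$.
Suppose that (a) and (b) hold for some $i<n$.

Let $\FF '$ be the algebraic closure of $\FF (y_1,\ldots ,y_{n-i})$,
where the $y_j$ are independent variables. Consider the points $\gamma$
of $X_i$ over $\Omega _{\FF '}$ with $u=\pi y$. They have local degree at
most $D^c$ over $K_{\FF '}$. The slice of $B$ given by $u=\pi y$ is a
$D^c$-disc of dimension $i<n$ over $\FF '$, and its center can be chosen
near any such $\gamma$. By the induction hypothesis,
$v(\rho \ev \gamma )\le D^c$. Since $\FF$ is infinite, some $\FF$-linear
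combination $\rho '=\rho '_{i+1}$ satisfies
$v(\rho '\ev \gamma )=v(\rho \ev \gamma )$ for all these $\gamma$.

Let $\Psi \in K_1\langle u\rangle$ be the norm of $\rho '$ from
$\mathcal A_i$. Its values are products of $\delta$ values of $\rho '$.
Hence $v(\Psi )\ge 0$, while the series $\Psi (\pi u)$ has Gauss
valuation $v(\Psi (\pi y))=E\le D^c$. The terms of degree $h$ in
$\Psi (\pi u)$ have valuation at least $h/s$. Thus its normalized
reduction has degree $\omega \le sE$.

Restrict to the polydisc $|u|\le |\pi |$, and change the coordinates $u$
so that $\Psi$ is distinguished of degree $\omega$ in $w_{n-i}$. Since
$\Psi \in \rho '\mathcal A_i$, Weierstrass division shows that
$\mathcal A_{i+1}$ is a finite module of rank at most $\delta \omega$
over $K_1\langle w_1,\ldots ,w_{n-i-1}\rangle$. It is therefore a
complete intersection. Being Cohen-Macaulay and finite over a regular
ring of the same dimension, it is locally free. This proves (a).

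To prove (b), put $\varrho =H_i/(2\omega +1)$. Let $\mathcal D$ be the
one-dimensional disc of radius $|x|^\varrho$ through $u(\alpha _i)$ in
the direction $w_{n-i}$. Let $V$ be the connected component of its
preimage in $X_i$ which contains $\alpha _i$.

Suppose that $\rho '$ has no zero on $V$. Then its norm from $V$ is a
unit on $\mathcal D$, so it has constant valuation. This valuation is at
least $H_i$, as we see at $u(\alpha _i)$. Hence $v(\Psi )\ge H_i$
throughout $\mathcal D$. But by Weierstrass preparation,
$v(\Psi )\le E+\omega \varrho <H_i$ at some point of $\mathcal D$. This
contradiction shows that $\rho '$ has a zero $\alpha _{i+1}\in V$.

Let $\chi (u,X)$ be the characteristic polynomial of a coordinate $w_j$
on $\mathcal A_i$. Its coefficients have norm at most 1, so
$v(\chi (u(\alpha _i),w_j))\ge \varrho$ on $V$. Thus $w_j$ maps $V$ into
a finite union of discs of radius $|x|^{\varrho /\delta }$, and by
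connectedness into one of them. Hence
$v(w(\alpha _{i+1})-w(\alpha _i))\ge \varrho /\delta$, which gives (b).

After $n$ steps, $\gamma =\alpha _n$ has the required properties. No
$\rho '_{i+1}$ vanishes identically on $X_i$, so the coefficient vectors
of $\rho _1',\ldots ,\rho _n'$ in $\FF ^m$ are linearly independent. They
do not span $\FF ^m$, because $\gamma$ is not a zero of $\rho$. Hence
$m>n$. $\quad \Box$

\medskip
{\it Proof of Theorem 1}. Assume the theorem for dimensions less than
$n=\dim B$; for $n=0$ nothing is assumed. Suppose that $\rho$ has no zero
in $B$. Choose first a large $L$, and then a large $\kappa$. Replacing
$D$ by a fixed power of it, we may assume that $D$ is large in terms of
$L$.

Lemma 7 gives $\gamma \in B$ of local degree at most $D_1=D^c$, with
$v(\rho \ev \gamma )\ge D^{\kappa -c}$. Apply Sect. 4 to $\gamma$ and
$D_1$. Since $T\le D_1^{c(L)}$, we have $\rho _j\in \rr$ by (\ref{gap}).

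There are $s-n$ independent $\FF$-linear forms in $\xi$ which are
constant on $B$, and their values have size at most $D^c$. The
corresponding monic equations generate an ideal $J\subset \p _0$ of
dimension $n+1$ which vanishes on $B$. Taking generic linear combinations
of generators of $\p _0$, we find a set $h'\subset \p _0$ of at most
$n+1-a$ polynomials such that $\p _0$ is a minimal prime of $(J,h')$.
Similarly, by (\ref{star}), there is a set $h''\subset \rr$ of at most
$a+g-b$ polynomials such that $\rr$ is a minimal prime of $(\p ^*,h'')$.
All these polynomials have degree at most $d^c$. By Lemma 5, the system
$h=(h',h'')$ has at most
$$
n+1+g-b\le n
$$
equations.

The set $B_1=\{ \xi \in B:\ v(\xi -\gamma )\ge 2T\}$ is a $T^c$-disc with
$\gamma \in B_1^-$, and $v(h\ev \gamma )\ge T^L$. Since $L$ is large,
Lemma 7 shows that $h$ has a zero $\gamma '\in B_1$.

By Lemma 1, there are $\theta '\notin \p _0$ and $\theta ''\notin \rr$,
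of degree at most $d^c$, and an integer $m'$, such that
$$
\theta '\p _0^{m'}\subset (J,h'),\qquad
\theta ''\rr ^{m'}\subset (\p ^*,h'').
$$
By (\ref{gap}) and (\ref{lip}), neither $\theta '$ nor $\theta ''$
vanishes at $\gamma '$. The first inclusion shows that $\gamma '$ is a
zero of $\p _0$. By Lemma 6 it is a zero of $\p$, and by Lemma 4(i) it is
a zero of $\p ^*$. The second inclusion shows that it is a zero of $\rr$,
hence of $\rho$. This is a contradiction. $\quad \Box$

\section{EXPONENTIAL POLYNOMIALS}

Consider an $\F$-linear polynomial
\begin{equation}\label{phi}
\varphi (\zeta )=a_0\zeta +a_1\zeta ^q+\cdots +a_r\zeta ^{q^r},\qquad
r\ge 1,\ \ a_j\in \K ,\ \ a_r\ne 0,
\end{equation}
where $a_0=x$ or $a_0=x^{-1}$. Its exponential is the series
$e(\zeta )=\sum _{l\ge 0}e_l\zeta ^{q^l}$ with $e_0=1$ and
$e(a_0\zeta )=\varphi (e(\zeta ))$. For $\varphi =x\zeta +\zeta ^q$ it is
$e_C$.

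This covers the exponential of any Drinfeld module of generic
characteristic at any place. Indeed, take a non-constant element $a_0$ of
the ring of operators which has a zero or a pole at that place, and let
$\varphi$ be its action. The case $a_0=x$ corresponds to the finite
places.

Let $e$ converge at $z$. If $a_0=x$, put
$$
U=\sum _{m\ge 0}e(x^mz)t^{-m-1},\qquad \tilde a_j=a_j.
$$
If $a_0=x^{-1}$, put $U=x^{-1}\sum _{m\ge 1}e(x^mz)t^{-m}$ and
$\tilde a_j=-tx^{q^j}a_j$. In both cases the functional equation of $e$
gives
\begin{equation}\label{U}
(t-x)U=e(z)+\sum _{j=1}^r\tilde a_j\,\sigma ^jU.
\end{equation}
The series $U-z/(t-x)$ converges for $|t|>|x|^q$. Putting $t=x$, we get
\begin{equation}\label{z}
z=e(z)+\sum _{j=1}^r\tilde a_j(x)\,\sigma ^jU(x).
\end{equation}
For the Carlitz module this is, in view of (\ref{int}), the integral
representation quoted in the Introduction.

In the rest of this section $a_1,\ldots ,a_r$ are algebraic over $k$.
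Conjugating $\varphi$ by a scalar, we may assume that they are integral
over $\F [x]$. By induction, $v(e_l)\ge -(q^l-1)/(q-1)$. Hence $e$ maps
the disc $|z|\le |x|^2$ isometrically onto itself. Let $B_0\subset \K ^n$
be the $n$-th power of this disc. An {\it exponential polynomial} of
degree at most $D$ is a function
$$
P(x,z_1,\ldots ,z_n,e(z_1),\ldots ,e(z_n))
$$
on $B_0$, where $P$ is a polynomial over $\F$ of total degree at most
$D$.

\begin{teo}
There is $\kappa =\kappa (\varphi ,n)$ with the following property. Let
$2\le R\le D$ be integers, and let $\beta \in B_0$ satisfy
$[K(\beta ):K]\le D$. If exponential polynomials $P_1,\ldots ,P_m$ of
degree at most $D$ have no common zero with $|z-\beta |\le |x|^R$, then
$$
\max _i|P_i(x,z,e(z))|\ge q^{-D^\kappa }\quad \mbox{for }\
|z-\beta |\le |x|^{R+1}.
$$
\end{teo}

{\it Proof}. Let $U_i$ correspond to $z_i$. Put $\xi _i=x^{-2}e(z_i)$ and
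$f_{ij}=x^{-2}\sigma ^jU_i$, $1\le j\le r$. Then $\| f_{ij}\| \le 1$.
With $Q=t-x^q$, the equation (\ref{U}) gives
$$
Qf_{i1}=x^{2q-2}\Bigl( \xi _i^q+\sum _{j=1}^r\sigma \tilde a_j\cdot
\sigma f_{ij}\Bigr) ,\qquad
Qf_{ij}=x^{2q-2}Q\,\sigma f_{i,j-1}\quad (j\ge 2).
$$
This is a normalized system with $Q_0=t$ and with the parameters
$\xi _1,\ldots ,\xi _n$, $a_1,\ldots ,a_r$. Its determinant $\det A$ is,
up to sign, a monomial in $t,x,Q,a_r$. So for a suitable $\mu$ all points
with the given values of $a_j$ are regular.

The polydisc $|z-\beta |\le |x|^R$ corresponds to a $D^c$-disc $B$ of
dimension $n$, on which the $a_j$ are constant. We can choose its center
so that the smaller polydisc corresponds to $B^-$. By (\ref{z}), each
$P_i$ is a polynomial of degree at most $cD$ in $x$, the parameters, and
the values $f_{ij}(x)$. Now apply Theorem 1. $\quad \Box$

\begin{cor}
Let $z\in B_0$ be an isolated common zero of some exponential
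polynomials. There is $\kappa '$ such that for every exponential
polynomial $P$ of degree at most $D$, $D\ge 2$, either $P(x,z,e(z))=0$ or
$$
|P(x,z,e(z))|\ge q^{-D^{\kappa '}}.
$$
Thus the field $k(z,e(z))$ has finite transcendence type.
\end{cor}

{\it Proof}. Being an isolated zero of an ideal of a Tate algebra over a
finite extension of $K$, the point $z$ is algebraic over $K$. Fix a
polydisc with center $z$ containing no other zero. Add $P$ to the given
system and apply Theorem 2. $\quad \Box$

\medskip
The next result is a counterpart of the decision problem for the real
exponential, which was reduced to Schanuel's conjecture in \cite{MW}.

\begin{cor}
For given $\varphi$ and $n$, there is an algorithm which decides whether
a finite set of exponential polynomials has a common zero in $B_0$.
\end{cor}

{\it Proof}. In the inequality $\max |P_i|<q^{-N}$ we may replace $e$ by
a partial sum. Hence its solvability in a polydisc with algebraic center
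is decidable, by the decidability of algebraically closed valued fields
\cite{R}. We run two searches.

The first looks for $N$ such that the inequality has no solution in
$B_0$. It succeeds exactly when there is no common zero, since in that
case the $P_i$ generate the unit ideal.

The second looks for a point $\beta \in B_0$ algebraic over $k$, and a
bound $D\ge 2$ for the degrees of $\beta$ and of the $P_i$, such that the
inequality with $N\ge D^\kappa$ has a solution with
$|z-\beta |\le |x|^3$. By Theorem 2 and the density of $\bar k$, it
succeeds exactly when there is a common zero. $\quad \Box$

\section{VOLKENBORN-TYPE INTEGRALS}

We turn to exact relations, beginning with a normalized system.

\begin{lem}
If $\alpha$ is any point of a disc $B$ of dimension $s$, then
\begin{equation}\label{ineq}
\td _\FF \FF (x,\alpha ,f_\alpha (x))\ge
1+\td _{\FF (t,x,\alpha )}\FF (t,x,\alpha ,f_\alpha ).
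\end{equation}
\end{lem}

{\it Proof}. Let $I\subset \FF [x,\xi ,Z]$ and
$I'\subset \FF [t,x,\xi ,Y]$ be the ideals of polynomials having the zero
$\alpha$.

Suppose first that $\alpha$ has finite local degree and is an isolated
zero of $I$. Apply Sect. 4 to $\gamma =\alpha$, with $L$ and $D$ large.
By (\ref{gap}), $I\subset \rr$ and $I'\subset \p$. By Theorem 1, the
ideal $\rr$ has a zero in the $T^c$-disc $v(\xi -\alpha )\ge 2T$. This
zero must be $\alpha$, so that $\rr =I$. Lemma 6 now gives $\p =I'$. Thus
(\ref{ineq}) is the inequality of Lemma 5.

In the general case let $K_1=K_\FF (\beta )$, and let $w$ be the
coordinates on $B$. Let $\mathfrak q\subset K_1\langle w\rangle$ be a
prime ideal which vanishes at $\alpha$ and is minimal over the functions
$P\ev \xi$, $P\in I$. After a linear change of coordinates over $\FF$,
the ring $K_1\langle w\rangle /\mathfrak q$ is a finite extension of
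$K_1\langle w_1,\ldots ,w_n\rangle$ for some $n\le s$.

Let $\FF '$ be the algebraic closure of $\FF (y_1,\ldots ,y_n)$. The
substitution $w_i=y_i$, $i\le n$, extends to an embedding of
$K_1\langle w\rangle /\mathfrak q$ into $\Omega _{\FF '}$. We get a point
$\gamma$ of $B$ over $\FF '$, of finite local degree, whose ideal in
$K_1\langle w\rangle$ is $\mathfrak q$.

Near $\gamma$ the zeros of $I$ are those of $\mathfrak q$. The conditions
$w_i=y_i$ are locally given by polynomial equations over $\FF '[x]$.
Hence $\gamma$ satisfies over $\FF '$ the assumptions of the first case,
and (\ref{ineq}) holds for $\gamma$ and $\FF '$. The left-hand side for
$\gamma$ does not exceed that for $\alpha$, since $\gamma$ is a zero of
$I$.

It remains to compare the right-hand sides. The field $\FF '$ is
algebraic over $\FF (x,\gamma )$, so there we may replace it by $\FF$.
For $P\in \FF [t,x,\xi ,Y]$ expand $P\ev \xi$ in an $\FF$-basis of
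$\FF [t,Q_0^{-1}]$. This basis is orthonormal over $\Omega _{\FF '}$, and
the coefficients belong to $K_1\langle w\rangle$. If $P\ev \gamma =0$,
they lie in $\mathfrak q$, whence $P\ev \alpha =0$. So every relation of
$(t,x,\gamma ,f_\gamma )$ over $\FF$ holds for $(t,x,\alpha ,f_\alpha )$.
On the other hand, every relation of $(x,\alpha )$ lies in $I$ and holds
for $(x,\gamma )$. Therefore the right-hand side for $\gamma$ is at least
that for $\alpha$. $\quad \Box$

\begin{teo}
Let $k\subset F\subset \K$ be a field. Suppose that $f\in \mathcal H^r$
satisfies
$$
\sigma f=Mf+M_0,\qquad M\in GL_r(F(t)),\ \ M_0\in F(t)^r,
$$
where none of $\sigma ^jM$, $\sigma ^jM_0$, $j\ge 0$, has a pole at
$t=x$. Then
$$
\td _kF(f(x))\ge \td _{\K (t)}\K (t)(f).
$$
\end{teo}

{\it Proof}. We may assume that $F$ is algebraically closed. The
replacement of $f$ by $\sigma f$ does not increase the left-hand side and
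does not change the right-hand side. The same is true for the replacement
of $f$ by $(f-f_0)/\lambda$, where $f_0\in F[t,t^{-1}]^r$ and
$0\ne \lambda \in k$. Both operations preserve the hypotheses, and we use
them to normalize the system.

Write it in the form (\ref{sys}) over $F[t]$, with $\det A\ne 0$ and
$v(Q)=0$. Multiplying by a polynomial over $\overline{\mathbf F}_q$, we
may assume that the reduction $Q_0$ of $Q$ lies in $\F [t]$.

The second operation multiplies $A$ by $\lambda ^{q-1}$. Choose $\lambda$
so that the new matrix has $v(A)>0$. Since $F$ is dense in $\K$, we can
then choose $f_0$ so that the new solution has $\| f\| <1$. Now
$v(A_0)>0$ by (\ref{sys}). Multiply the system by a power of $t$, so that
$A_0$ is again a polynomial.

Next apply $\sigma$ sufficiently many times. This does not change $Q_0$.
The valuations of $Q-Q_0$, $A_0$ and $A$ become at least $\nu +1$. Also
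$\det A$ becomes non-zero at all the points $t=x^{q^{-j}}$, $j\ge 0$,
because originally it vanished at only finitely many of them.

Let $\alpha$ be the list of the coefficients of $Q-Q_0$, $A_0$ and $A$,
divided by $x^{\nu +1}$. Replacing them by parameters, we get a
normalized system with $f=f_\alpha$ and $f(x)=f_\alpha (x)$. At
$\xi =\alpha$ the numbers $v(\det A(x^{q^{-j}}))$ are finite and tend to
$v(\det A)$, so they are bounded by some $\mu$. All points with
$v(\xi -\alpha )>\mu$ are then regular. Hence $\alpha$ lies in a disc of
dimension $s$, and the result follows from Lemma 8. $\quad \Box$

\begin{cor}
Let $u=(u_1,\ldots ,u_r)$ be differentiable $\F$-linear functions on $O$,
with generating functions $U_i$. Suppose that
$$
u^q=\sum _{j=0}^NB_j\Delta ^ju,\qquad
\det \Bigl( \sum _{j=0}^NB_jt^j\Bigr) \ne 0,
$$
where the $B_j$ are matrices over $\K$ and $\Delta ^j$ is the $j$-th
power of $\Delta$. Let $F$ be generated over $k$ by the entries of the
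$B_j$ and the values $u_i(x^j)$, $j<N$. Then
$$
\td _kF\Bigl( \int \limits _Ou_1(y)\,dy,\ldots ,
\int \limits _Ou_r(y)\,dy\Bigr) \ge \td _{\K (t)}\K (t)(U_1,\ldots ,U_r).
$$
\end{cor}

{\it Proof}. We have $\sigma U=\sum B_j(t-x)^jU+M_0$ with
$M_0\in F[t]^r$. Apply Theorem 3 to $f=\sigma U$ and use (\ref{int}).
$\quad \Box$

\section{SCHANUEL'S CONJECTURE}

Let $\varphi$ be given by (\ref{phi}), with $a_0=x$ and arbitrary
$a_j\in \K$. Denote by $\mbox{End}(\varphi )\subset \K$ the ring of the
linear coefficients of the $\F$-linear polynomials commuting with
$\varphi$. For the Carlitz module it is $\F [x]$. Let $z_1,\ldots ,z_n$
be points of convergence of $e$, and let $U_i$ be the series attached to
them in Sect. 6.

\begin{lem}
If $z_1,\ldots ,z_n$ are linearly independent over
$\mbox{\rm End}(\varphi )$, then the series $\sigma ^jU_i$,
$1\le i\le n$, $0\le j<r$, are algebraically independent over $\K (t)$.
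\end{lem}

{\it Proof}. Suppose that there are non-zero relations $P(Y_{ij})$ over
$\K (t)$, and let $N$ be their least degree. We first show that $N=1$.

Put $\mathcal K=\K ((t^{-1}))$. Let $V\subset \mathcal K[Y]$ be the
$\mathcal K$-span of the relations of degree $N$. Put
$W_{ij}=Y_{ij}-\sigma ^jU_i$. Extend $\sigma$ to a ring automorphism
$\tau$ of $\mathcal K[Y]$ by
$$
\tau W_{ij}=W_{i,j+1}\ \ (j<r-1),\qquad
\tau W_{i,r-1}=a_r^{-1}\Bigl( (t-x)W_{i0}-\sum _{0<j<r}a_jW_{ij}\Bigr) .
$$
By (\ref{U}), $\tau$ maps $\K (t)[Y]$ to itself and relations to
relations. Hence $\tau V=V$.

Give $t$ the weight $r$ and $W_{ij}$ the weight $j$, and let
$\mbox{wt}\,P$ be the greatest weight of a monomial in $P$. The map
$\tau$ sends distinct monomials in $t,W$ to polynomials with distinct
leading monomials. So if $P$ is homogeneous of degree $h$ in $W$, then
$\mbox{wt}\,\tau P=\mbox{wt}\,P+h$.

For $P\in V$ let $P_h$ be its component of degree $h$ in $W$. By the
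minimality of $N$, the map $P\mapsto P_N$ is injective on $V$. Hence
$P_h$ is a $\mathcal K$-linear function of $P_N$, and
$\mbox{wt}\,P_h-\mbox{wt}\,P_N$ is bounded from above on $V$. But
$\tau ^{-1}$ increases this difference by $N-h$. Therefore $P_h=0$ for
$h<N$.

Take a relation $P$ of degree $N$ with the fewest terms, one of its
coefficients being 1. If $N\ge 2$, the polynomials
$\partial P/\partial Y_{ij}$ vanish at $W=0$. They are relations of
smaller degree, so they are zero. Differentiating the relation with
respect to $t$, we see that $\partial P/\partial t$ is a relation with
fewer terms, so it is zero too. Since $\K$ is perfect, $P$ is a $p$-th
power, where $p$ is the characteristic. This contradicts the minimality
of $N$. Thus $N=1$.

The rest is the usual argument on submodules of powers of a Drinfeld
module (cf. \cite{Y}). We have a non-trivial relation
$\sum p_{ij}(t)\sigma ^jU_i\in \K [t]$ with $p_{ij}\in \K [t]$. The
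coefficient of $t^{-m-1}$ in $t^h\sigma ^jU_i$ is
$\varphi ^{\circ h}(e(x^mz_i))^{q^j}$. The polynomials
$(\varphi ^{\circ h})^{q^j}$, $0\le j<r$, have distinct degrees. Hence
there are $\F$-linear polynomials $\psi _i$, not all zero, with
\begin{equation}\label{psi}
\sum _{i=1}^n\psi _i(e(z_i\zeta ))=0
\end{equation}
for all $\zeta =x^m$, and therefore identically in $\zeta$.

Choose such a relation with a minimal set of non-zero $\psi _i$,
containing $\psi _1$, say, and then with $\psi _1$ of least degree. Some
$\psi _i$ has a non-zero linear term, for otherwise we could extract a
$q$-th root. Replacing $\zeta$ by $x\zeta$, we see that
$(\psi _i\circ \varphi )$ is also a relation. Divide
$\psi _1\circ \varphi$ by $\psi _1$ on the right, with quotient $\chi$.
By minimality, $\psi _i\circ \varphi =\chi \circ \psi _i$ for all $i$.

Thus $\chi$ has the linear coefficient $x$, and the non-zero $\psi _i$
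are isogenies of Drinfeld modules from $\varphi$ to $\chi$. There is an
isogeny $\psi$ from $\chi$ to $\varphi$ \cite[Sect. 4.7]{G}. Its linear
term is non-zero, since $x^{q^m}\ne x$ for $m\ge 1$. The polynomials
$\psi \circ \psi _i$ commute with $\varphi$. Applying $\psi$ to
(\ref{psi}) and taking the linear term in $\zeta$, we get a non-trivial
linear relation between the $z_i$ over $\mbox{End}(\varphi )$.
$\quad \Box$

\begin{teo}
Let $a_0=x$. If $z_1,\ldots ,z_n\in \K$ are points of convergence of $e$,
linearly independent over $\mbox{\rm End}(\varphi )$, then
$$
\td _kk(a_1,\ldots ,a_r,z_1,\ldots ,z_n,e(z_1),\ldots ,e(z_n))\ge n.
$$
\end{teo}

{\it Proof}. Let $F$ be generated over $k$ by the $a_j$ and the $e(z_i)$.
By (\ref{U}), the vector $f=(\sigma ^jU_i)$, $1\le j\le r$, satisfies the
conditions of Theorem 3, with polynomial $M$ and $M_0$. Lemma 9 gives
$\td _kF(f(x))\ge rn$. By (\ref{z}), the field $F(f(x))$ is generated
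over $F(z_1,\ldots ,z_n)$ by the $(r-1)n$ numbers $\sigma ^jU_i(x)$,
$1\le j<r$. This implies the result. $\quad \Box$

\medskip
Consider some examples for the Carlitz module. Let $\alpha \ne 0$ be
algebraic over $k$, $|\alpha |\le |x|^2$, and let $y\in O$ be algebraic
of degree $n$ over $k$. Taking $z_i=y^{i-1}\log _C\alpha$, we find that
$$
\log _C\alpha ,\ \ C_y(\alpha ),\ \ldots ,\ C_{y^{n-1}}(\alpha )
$$
are algebraically independent. By induction, so are the iterates
$e_C(\alpha )$, $e_C(e_C(\alpha )),\ldots$. Corollary 1 supplies a
measure of algebraic independence in each of these cases.

Finally, Theorems 2 and 4 together give a quantitative form of Schanuel's
conjecture.

\begin{cor}
Let $z_1,\ldots ,z_n\in \K$, $|z_i|\le |x|^2$, be linearly independent
over $K$. There is $\kappa '$ with the following property. If polynomials
$P_i\in \F [x,X_1,\ldots ,X_{2n}]$ of degree at most $D$, $D\ge 2$,
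define over $k$ an algebraic set of dimension less than $n$, then
$$
\max _i|P_i(x,z,e_C(z))|\ge q^{-D^{\kappa '}}.
$$
\end{cor}

{\it Proof}. Since $K$ is locally compact, linear independence over $K$
holds throughout some polydisc containing $z$. Choose its center in
$\bar k^n$, sufficiently close to $z$. By Theorem 4, the exponential
polynomials $P_i$ have no common zero in this polydisc. It remains to
apply Theorem 2. $\quad \Box$

\end{document}
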